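\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\Sph{\mathbb{S}^{d-1}}
\def\OO{\mathcal{O}}
\def\EE{\mathcal{E}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{\bf Resonances and convexity of obstacles\\ in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the Dirichlet or Neumann Laplacian outside a smooth compact obstacle in a Euclidean space of even dimension, and prove that its resonances determine whether the obstacle is convex. No assumption is made on trapping, curvature, symmetry or the number of components. The proof shows that the mean area of the shadows of the obstacle is a resonance invariant.
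\end{abstract}

\section{Introduction}

Inverse spectral theory asks which properties of a body can be recovered from its frequencies of vibration. For waves propagating outside the body, the role of the frequencies is played by the resonances; see \cite{DH} for a survey. Convexity is one of the simplest properties of a shape, and it is a hypothesis in a large part of scattering theory. To our knowledge, it has remained open whether convexity can be read off from the eigenvalues of a smooth drum, or from the resonances of a smooth obstacle. In this paper we answer the second question in all even dimensions.

By an \emph{obstacle} we mean the closure $\OO\subset\RR^d$, $d\ge2$, of a nonempty bounded open set with $C^\infty$ boundary, such that $\Omega=\RR^d\setminus\OO$ is connected. The obstacle itself may be disconnected. Let $P$ be the operator $-\Delta$ in $L^2(\Omega)$ with the Dirichlet or the Neumann boundary condition, and put $R(\lambda)=(P-\lambda^2)^{-1}$ for $0<\arg\lambda<\pi$. For even $d$, the operator $R(\lambda):L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically to the Riemann surface $\Lambda$ of the logarithm. Its poles in $\Lambda$ are the \emph{resonances}. We always count a resonance $\lambda_0$ with its multiplicity $\mu(\lambda_0)$, which is the rank of the residue.

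The usual way from resonances to geometry goes through the determinant of the scattering matrix $S(\lambda)$. The Birman--Krein formula and the expansion of the heat trace give, as $t\to0+$,
\begin{equation}\label{heat}
\frac1{2\pi i}\int_0^\infty e^{-t\lambda^2}\,d\log\det S(\lambda)
=-\frac{|\OO|}{(4\pi t)^{d/2}}\mp\frac{|\partial\OO|}{4(4\pi t)^{(d-1)/2}}+O(t^{1-d/2}),
\end{equation}
see \cite{JK,C98,BG}. Here $|\OO|$ is the volume, $|\partial\OO|$ is the area, and the upper sign corresponds to the Dirichlet condition. The further heat invariants are integrals of local expressions in the curvature of $\partial\OO$.

We will use a nonlocal quantity instead. For $\omega\in\Sph$ let $\OO_\omega$ be the orthogonal projection of $\OO$ onto $\omega^\perp$, and define the \emph{total shadow}
\[
\Sh(\OO)=\int_{\Sph}|\OO_\omega|\,d\omega .
\]
Our main results are the following two theorems (subsection \ref{ssinv}).

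\begin{theorem}\label{th-data}
Let $d$ be even. The resonances of an obstacle $\OO\subset\RR^d$ determine:
\begin{itemize}
\item whether the boundary condition is the Dirichlet or the Neumann one;
\item the volume $|\OO|$ and the area $|\partial\OO|$;
\item the total shadow $\Sh(\OO)$;
\item the integral of $k(\ell)-1$ over all lines $\ell$ meeting $\OO$, where $k(\ell)$ is the number of components of $\ell\cap\OO$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{th-main}
Let $d$ be even, and let two obstacles in $\RR^d$ have the same resonances. If one of them is convex, then so is the other.
\end{theorem}

As a consequence, the obstacles isoresonant with a given convex one form a bounded and non-degenerating family modulo translations (Corollary \ref{cor}). In odd dimensions we obtain less: convexity is determined by the eigenvalues of the scattering matrix, but we do not know whether it is determined by the resonances (Remark \ref{rem-odd}).

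Let us mention the closest earlier work. Hassell and Zworski \cite{HZw} proved that a ball in $\RR^3$ is determined by its Dirichlet resonances, and Christiansen \cite{C08} treated Neumann balls in all odd dimensions. Zelditch \cite{Z} obtained uniqueness within a class of symmetric analytic planar obstacles, and Hassell and Zelditch \cite{HZe} studied the compactness of isophasal planar obstacles. For potentials in even dimensions, Christiansen \cite{C19}, developing a method of S\'a Barreto, showed that the resonances determine $\det S$. We borrow from there the use of $\log\lambda$ as a complex variable and the comparison of low and high energies. The relation between the sheets of $\Lambda$ and the determinants $\det\big(1+m(S-1)\big)$, $m\in\ZZ$, is due to Christiansen and Hislop \cite{CH}. We use it to recover the individual eigenvalues of $S(\lambda)$, and hence the total cross section.

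For strictly convex obstacles, the cross section tends at high energy to twice the area of the shadow \cite{MT}; see \cite{GI} for the distribution of the eigenvalues of $S(\lambda)$ in this case. For non-convex bodies this limit can fail to exist \cite{LSV}, and general upper bounds are given in \cite{LV}. We need an averaged limit which holds for every obstacle. We derive it from the finite speed of propagation, using a time-dependent view of cross sections in the spirit of \cite{ES}.

\section{Definition of the scattering matrix}

In this section and in the next one the parity of $d$ plays no role.

\subsection{Basic facts on obstacle scattering}

Fix a ball $B_\rho=\{|x|<\rho\}$ containing $\OO$ and a real function $\chi\in C_c^\infty(B_\rho)$ equal to $1$ near $\OO$. Let $n$ be the unit normal pointing out of $\OO$. For $\omega\in\Sph$ put
\begin{equation}\label{u}
e_\omega(x)=e^{i\lambda\omega\cdot x},\qquad
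u_\omega=(1-\chi)e_\omega-R(\lambda)[\Delta,\chi]e_\omega .
\end{equation}
Thus $(\Delta+\lambda^2)u_\omega=0$ in $\Omega$, the boundary condition is satisfied, and $u_\omega-e_\omega$ is outgoing. Set
\begin{equation}\label{W}
\begin{aligned}
W(\theta,\omega;\lambda)&=\int_{\RR^d}e_{-\theta}\,(\Delta+\lambda^2)\big((1-\chi)u_\omega\big)\,dx\\
&=\int_{\partial\OO}\big(e_{-\theta}\,\partial_nu_\omega-u_\omega\,\partial_ne_{-\theta}\big).
\end{aligned}
\end{equation}
By Green's formula, both expressions equal the corresponding flux through $\partial B_\rho$. The function $W$ is holomorphic for $\im\lambda>0$. By the limiting absorption principle it is continuous up to $\RR\setminus\{0\}$.

The scattering matrix is the operator $S(\lambda)=1+A(\lambda)$ in $L^2(\Sph)$, where $A(\lambda)$ is of trace class and has the kernel
\[
A(\theta,\omega;\lambda)=-ia\lambda^{d-2}\,W(\theta,\omega;\lambda),\qquad a=\pi(2\pi)^{-d}.
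\]
For $\lambda>0$ the operator $S(\lambda)$ is unitary, which gives the optical theorem
\begin{equation}\label{opt}
\int_{\Sph}|A(\theta,\omega;\lambda)|^2\,d\theta=-2a\lambda^{d-2}\im W(\omega,\omega;\lambda).
\end{equation}
For such $\lambda$ the operator $A(\lambda)$ is normal, and its nonzero eigenvalues $\alpha_j(\lambda)$, repeated according to multiplicity, satisfy $|1+\alpha_j|=1$. We write
\begin{equation}\label{sigma}
\sigma(\lambda)=\iint|A(\theta,\omega;\lambda)|^2\,d\theta\,d\omega=\sum_j|\alpha_j(\lambda)|^2 .
\end{equation}
Up to a constant factor, $\lambda^{1-d}\sigma(\lambda)$ is the total cross section averaged over the incident directions. Finally, we introduce
\[
Z(\lambda,w)=\det\big(1+wA(\lambda)\big),\qquad w\in\CC .
\]

\subsection{Low energies}

The next lemma is of a classical type. The properties of layer potentials used in it can be found in \cite[Chapter 3]{F} and \cite[Chapter 8]{McL}.

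\begin{lemma}\label{low}
(1) As $\lambda\to0$ with $0\le\arg\lambda\le\pi$, one has $W=O(1)$ for the Dirichlet condition and $W=O(|\lambda|)$ for the Neumann condition, uniformly in $\theta$ and $\omega$.

(2) For $d=2$ and the Dirichlet condition there is $b\in\RR$ such that
\[
Z(e^\xi,2)=\frac{\xi+b+3\pi i/2}{\xi+b-\pi i/2}+O\big(|\xi|e^{2\xi}\big),\qquad\xi\to-\infty .
\]
\end{lemma}

\begin{proof}
Let $G_\lambda$ be the outgoing fundamental solution of $-\Delta-\lambda^2$. We look for $u_\omega$ in the form $e_\omega-\int_{\partial\OO}G_\lambda(\cdot-y)\phi(y)\,dy$. Then $W=\int_{\partial\OO}e_{-\theta}\,\phi$.

The Neumann condition reads $(-\frac12+K'_\lambda)\phi=\partial_ne_\omega=O(|\lambda|)$, where $K'_\lambda$ is the adjoint double layer operator. As $\lambda\to0$ one has $K'_\lambda\to K'_0$ in norm on $L^2(\partial\OO)$, and $-\frac12+K'_0$ is invertible because $\Omega$ is connected. Hence $\phi=O(|\lambda|)$.

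The Dirichlet condition reads $L_\lambda\phi=e_\omega$, where $L_\lambda:H^{-1/2}(\partial\OO)\to H^{1/2}(\partial\OO)$ is the single layer operator. For $d\ge3$ it converges in norm to the invertible operator $L_0$, so $\phi=O(1)$.

For $d=2$, take $\rho_0$ so large that the operator $L_*$ with the kernel $\frac1{2\pi}\log(\rho_0/|x-y|)$ is positive and invertible. The expansion of the Hankel function gives
\[
L_\lambda=L_*+\beta\,1\otimes1+O\big(|\lambda^2\log\lambda|\big),\qquad
\beta=-\frac{\log\lambda}{2\pi}+\beta_0+\frac i4,\quad\beta_0\in\RR .
\]
Put $\phi_*=L_*^{-1}1$ and $\nu=\int_{\partial\OO}\phi_*>0$. The Krein formula for a rank one perturbation is
\[
(L_*+\beta\,1\otimes1)^{-1}=L_*^{-1}-\frac{\phi_*\otimes\phi_*}{\nu+1/\beta}.
\]
This operator stays bounded as $\lambda\to0$. Therefore it differs from $L_\lambda^{-1}$ by $O(|\lambda^2\log\lambda|)$, and (1) is proved. Moreover,
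\[
\int_{\partial\OO}L_\lambda^{-1}1=\frac1{\beta+1/\nu}+O\big(|\lambda^2\log\lambda|\big).
\]
By the cyclicity of the determinant, $Z(\lambda,2)=\det(1-iL_\lambda^{-1}M_\lambda)$, where $M_\lambda$ has the kernel $2a\int e^{i\lambda\omega\cdot(x-y)}d\omega$. Since $4\pi a=1$ and the kernel is smooth and even in $\lambda$, we have $M_\lambda=1\otimes1+O(|\lambda|^2)$ in trace norm. Hence
\[
Z(\lambda,2)=1-\frac{i}{\beta+1/\nu}+O\big(|\lambda^2\log\lambda|\big),
\]
which is (2) with $b=-2\pi(\beta_0+1/\nu)$.
\end{proof}

\section{The cross section at high energies}

\subsection{Computation in terms of the wave equation}

We use the notation $\hat f(\lambda)=\int e^{i\lambda t}f(t)\,dt$ and $\Box=\partial_t^2-\Delta$. Fix a real function $g\in C_c^\infty(-1,1)$ with $\|g'\|_{L^2}=1$. For $0<\epsilon<1$ put $f(t)=\epsilon^{1/2}g(t/\epsilon)$, so that
\[
\|f'\|_{L^2}=1,\qquad\|f\|_{L^2}=O(\epsilon).
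\]
Fix $\omega$, write $x=y+s\omega$ with $y\in\omega^\perp$, and let $T=\rho+1$. The plane pulse $U_0(t,x)=f(t-s)$ vanishes on $B_\rho$ for $|t|\ge T$.

Let $U$ be the solution of $\Box U=0$ in $\RR\times\Omega$ which satisfies the boundary condition and equals $U_0$ for $t\le-T$. Explicitly, $U=(1-\chi)U_0+U_1$, where $U_1$ is the forward solution of $(\partial_t^2+P)U_1=-[\Delta,\chi]U_0$. The function $U$ is real and smooth. Define
\begin{gather*}
F=-\Box\big((1-\chi)U\big)=-[\Delta,\chi]U,\\
K(t)=\int F(t+\omega\cdot x,x)\,dx,\qquad c(\tau)=\int K(t+\tau)f'(t)\,dt .
\end{gather*}
The function $c$ is real, continuous and polynomially bounded, and it vanishes for $\tau\ll0$. Taking the Laplace transform and comparing with \eqref{u} and \eqref{W}, we find for $\im\lambda>0$
\[
\hat K(\lambda)=\hat f(\lambda)W(\omega,\omega;\lambda),\qquad
\hat c(\lambda)=i\lambda\,\hat f(\lambda)\hat f(-\lambda)\,W(\omega,\omega;\lambda).
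\]
By Lemma \ref{low}(1) the last expression is continuous in the closed upper half-plane. Its restriction to $\RR$ is therefore the distributional Fourier transform of $c$.

The even part of $c$ has the Fourier transform $\re\hat c$. This is an even function, and it is nonnegative by \eqref{opt}. Testing against Gaussians and using monotone convergence, we obtain
\begin{equation}\label{c1}
c(0)=\frac1\pi\int_0^\infty\re\hat c\,d\lambda
=\frac1{2\pi a}\int_0^\infty\lambda^{3-d}|\hat f(\lambda)|^2\int_{\Sph}|A(\theta,\omega;\lambda)|^2\,d\theta\,d\lambda .
\end{equation}

Now we compute $c(0)$ in another way. Let
\[
\EE(V_1,V_2)=\int\big(\partial_tV_1\,\partial_tV_2+\nabla V_1\cdot\nabla V_2\big)\,dx
\]
be the energy form at a given time. The function $V=(1-\chi)U-U_0$ solves $\Box V=-F$ in the whole space and vanishes for $t\le-T$. At time $T$ it is thus supported in $|x|\le\rho+2T$. Since $\frac d{dt}\EE(V,U_0)=-\int F\,\partial_tU_0\,dx$, we get
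\begin{equation}\label{c2}
c(0)=\iint F\,\partial_tU_0\,dx\,dt=-\EE(V,U_0)\big|_{t=T}=\int_{\omega^\perp}\big(2-m_\epsilon(y)\big)\,dy,
\end{equation}
where
\[
m_\epsilon(y)=\int(\partial_tU-\partial_sU)(T,y+s\omega)\,f'(T-s)\,ds .
\]
The last integrand in \eqref{c2} vanishes for $|y|>\rho+2T$.

\subsection{The averaged limit}

We use the standard local energy inequality, which holds for both boundary conditions. If $\gamma$ is a locally Lipschitz function on $\Omega$ with $|\nabla\gamma|\le1$ and with bounded sublevel sets, then for every $r$
\begin{equation}\label{cone}
t\mapsto\int_{\Omega\cap\{\gamma+t<r\}}\big(|\partial_tU|^2+|\nabla U|^2\big)\,dx\quad\text{is nonincreasing.}
\end{equation}
Take first $\gamma=|x|$. For $|t|\le T$ the energy of $U$ in any fixed ball is then bounded uniformly in $\epsilon$ and $\omega$. By the Cauchy--Schwarz inequality, $2-m_\epsilon$ is uniformly bounded in $L^2(\omega^\perp)$, and so $c(0)$ is uniformly bounded too.

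\begin{lemma}\label{shadow}
For every $\omega$ one has $c(0)\to2|\OO_\omega|$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
We split the integral in \eqref{c2} according to the position of the line $\ell_y=y+\RR\omega$.

Suppose that $\ell_y$ contains an interior point $x_*$ of $\OO$, and let $x_0\in\ell_y$ satisfy $|\omega\cdot x_0-T|\le\epsilon$. Consider a path of length at most $2T+\epsilon$ from the slab $|s+T|\le\epsilon$ to $x_0$. If it has a point at distance $\delta$ from $\ell_y$, then
\[
(2T-2\epsilon)^2+\delta^2\le(2T+\epsilon)^2 .
\]
Hence the path passes within $O(\sqrt\epsilon)$ of $x_*$, and for small $\epsilon$ it cannot lie in $\Omega$. The data of $U$ at time $-T$ are supported in the slab. Applying \eqref{cone} with $\gamma$ the intrinsic distance to $x_0$ in $\Omega$, we see that the first derivatives of $U$ vanish at $(T,x_0)$. Thus $m_\epsilon(y)=0$ for small $\epsilon$.

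If $\ell_y$ meets $\OO$ but not its interior, then $y$ is a critical value of the projection $\partial\OO\to\omega^\perp$. Such $y$ form a null set by Sard's theorem. So $m_\epsilon\to0$ almost everywhere on $\OO_\omega$, and the $L^2$ bound gives
\[
\int_{\OO_\omega}(2-m_\epsilon)\,dy\to2|\OO_\omega| .
\]

Finally, let $\psi\in C_c^\infty(\omega^\perp\setminus\OO_\omega)$ be real. The beam $Y=\psi(y)U_0$ vanishes near $\OO$, and $\Box Y=-(\Delta_y\psi)U_0$ is $O(\epsilon)$ in $L^2$. Therefore $\frac d{dt}\EE(U,Y)=\int\partial_tU\,\Box Y\,dx=O(\epsilon)$ for $|t|\le T$. On the other hand,
\[
\EE(U,Y)\big|_{t=-T}=2\int\psi\,dy,\qquad\EE(U,Y)\big|_{t=T}=\int\psi\,m_\epsilon\,dy+O(\epsilon).
\]
Hence $2-m_\epsilon\to0$ weakly in $L^2(\omega^\perp\setminus\OO_\omega)$. These functions are supported in a fixed ball, so their integrals over $\omega^\perp\setminus\OO_\omega$ tend to zero.
\end{proof}

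We now integrate \eqref{c1} over $\omega$, insert $|\hat f(\lambda)|^2=\epsilon^3|\hat g(\epsilon\lambda)|^2$ and use dominated convergence. This proves the following result.

\begin{theorem}\label{th-high}
For every obstacle and for both boundary conditions,
\[
\lim_{\epsilon\to0}\ \epsilon^3\int_0^\infty\sigma(\lambda)\,\lambda^{3-d}\,|\hat g(\epsilon\lambda)|^2\,d\lambda=(2\pi)^{2-d}\Sh(\OO).
\]
\end{theorem}

Since $\sigma\ge0$ and $|\hat g|$ is bounded below on some interval in $(0,\infty)$, it follows in particular that
\begin{equation}\label{avg}
\int_X^{X+1}\sigma(e^\xi)\,d\xi=O\big(e^{(d-1)X}\big),\qquad X\to+\infty .
\end{equation}

\section{The case of even dimension}

From now on $d$ is even. Let $J$ be the operator $(Jv)(\theta)=v(-\theta)$ in $L^2(\Sph)$. We use two results of Christiansen and Hislop \cite[Proposition 2.1 and Theorem 4.5]{CH}.

\begin{prop}\label{ch}
The scattering matrix continues meromorphically to $\Lambda$, with poles of finite rank, and
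\[
S(\lambda)^{-1}=2-JS(e^{i\pi}\lambda)J .
\]
The order of $\det S$ at $\lambda_0\in\Lambda$, counted positively at zeros and negatively at poles, equals $\mu(\overline{\lambda_0})-\mu(\lambda_0)$, where $\overline{\lambda_0}=|\lambda_0|e^{-i\arg\lambda_0}$.
\end{prop}

\subsection{Estimates for the determinants}

The first part of the next lemma is the usual singular value estimate. The sign argument in the second part goes back to Lax and Phillips \cite{LP} and Beale \cite{Be}; see also \cite{CH}.

\begin{lemma}\label{est}
(1) For $\lambda=e^{\xi+i\eta}$ with $0<\eta<\pi$, and for $w\in\CC$,
\[
\log|Z(\lambda,w)|\le C\big(1+e^\xi+|\xi|+|\log\sin\eta|+\log(1+|w|)\big)^d .
\]
For fixed $\lambda>0$ the entire function $Z(\lambda,\cdot)$ has order zero.

(2) For $\kappa>0$ and $w\in\RR$ one has $|Z(i\kappa,w)|\ge1$.
\end{lemma}

\begin{proof}
For $v\in L^2(\Sph)$ write $e_v=\int v(\omega)e_\omega\,d\omega$ and $u_v=\int v(\omega)u_\omega\,d\omega$.

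(1) By \eqref{W} we have $A=ia\lambda^{d-2}EB$, where $Bv=[\Delta,\chi]u_v$ and $E:L^2(B_\rho)\to L^2(\Sph)$ has the kernel $e^{-i\lambda\theta\cdot x}$. The distance from $\lambda^2$ to $[0,\infty)$ is at least $|\lambda|^2\sin\eta$, and $\|\nabla R\|^2\le\|R\|+|\lambda|^2\|R\|^2$. Hence
\[
\|B\|\le Ce^{C|\lambda|}\Big(1+\frac1{|\lambda|^2\sin\eta}\Big).
\]
Replacing the kernel of $E$ by its Taylor polynomial of degree $k\ge1$ gives an operator of rank at most $Ck^{d-1}$, with an error at most $Ce^{C|\lambda|-k}$. So the $j$-th singular value of $wA$ is at most $\exp(L-j^{1/(d-1)}/C)$, where $L$ is a constant multiple of the expression in parentheses in the statement. By Weyl's inequality,
\[
\log|Z(\lambda,w)|\le\sum_j\log\Big(1+e^{L-j^{1/(d-1)}/C}\Big)\le CL^d .
\]
For fixed $\lambda>0$ the operator $B$ is still bounded, and the same computation gives $\log|Z(\lambda,w)|\le C_\lambda\big(1+\log(1+|w|)\big)^d$.

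(2) Let $\lambda=i\kappa$, and let $Q$ be the operator with the kernel $W(-\theta,\omega;i\kappa)$. The functions $e_\theta$ are real, so
\[
\langle Qv,v\rangle=\int_{\partial\OO}\big(\overline{e_v}\,\partial_nu_v-u_v\,\partial_n\overline{e_v}\big).
\]
The difference $u_v-e_v$ decays exponentially. The boundary condition and Green's formula give
\[
\pm\langle Qv,v\rangle=\int_\OO\big(|\nabla e_v|^2+\kappa^2|e_v|^2\big)+\int_\Omega\big(|\nabla(u_v-e_v)|^2+\kappa^2|u_v-e_v|^2\big),
\]
with the upper sign in the Dirichlet case. Thus $Q$ is semidefinite. The nonzero eigenvalues of $JQ$ are those of $\pm|Q|^{1/2}J|Q|^{1/2}$, and are therefore real. Since $d$ is even, the eigenvalues of $A=-ia(i\kappa)^{d-2}JQ$ are purely imaginary, and (2) follows.
\end{proof}

\subsection{The eigenvalues of $S(\lambda)$ in terms of resonances}

The identity in Proposition \ref{ch} can be written as $JA(e^{i\pi}\lambda)J=A(\lambda)\big(1+A(\lambda)\big)^{-1}$. Consequently $Z(e^{i\pi}\lambda,w)=Z(\lambda,w+1)/Z(\lambda,1)$. By Lemma \ref{est}(2), none of the functions $Z(\cdot,m)$, $m\in\ZZ$, vanishes identically. Iterating in both directions, we obtain
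\begin{equation}\label{sheets}
\det S(e^{im\pi}\lambda)=\frac{Z(\lambda,m+1)}{Z(\lambda,m)},\qquad m\in\ZZ .
\end{equation}

Consider now two obstacles with the same resonances, each carrying one of the two boundary conditions. We distinguish the associated objects by the indices $1$ and $2$. By Proposition \ref{ch} there is an entire function $h$ such that
\begin{equation}\label{h}
\det S_1(e^z)=e^{h(z)}\det S_2(e^z),\qquad z=\xi+i\eta\in\CC .
\end{equation}

\begin{lemma}\label{type}
The function $h$ has exponential type.
\end{lemma}

\begin{proof}
The function $v_{j,m}(z)=\log|Z_j(e^z,m)|$ is subharmonic in the strip $0<\eta<\pi$ and nonnegative on its middle line. Consider a circle of radius $r<\pi/2$ centered at $\xi_0+i\pi/2$. The mean of $v_{j,m}$ over this circle is nonnegative, so the mean of $|v_{j,m}|$ is at most twice the mean of its positive part. By Lemma \ref{est}(1) it is thus at most
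\[
C\big(e^{|\xi_0|}+|m|+|\log\cos r|\big)^d .
\]
Multiply this by $r(\pi^2/4-r^2)^{-1/2}$, and integrate over $0<r<\pi/2$ and over $|\xi_0-X|\le3$. The integral of the weight $(\pi^2/4-r^2)^{-1/2}$ along every horizontal chord of the disc $r<\pi/2$ equals $\pi$. Hence
\[
\int_{X-1}^{X+1}\int_0^\pi|v_{j,m}|\,d\eta\,d\xi\le C\big(e^{|X|}+|m|\big)^d .
\]
By \eqref{sheets}, almost everywhere in the strip one has
\[
\re h(z+im\pi)=v_{1,m+1}(z)-v_{1,m}(z)-v_{2,m+1}(z)+v_{2,m}(z).
\]
The mean value property on unit discs now gives $|\re h(z)|\le Ce^{d|z|}$. It remains to apply the Borel--Carath\'eodory inequality.
\end{proof}

\begin{lemma}\label{period}
One has $\re h=0$ on the lines $\eta=0$ and $\eta=\pi$, and $h(z+2\pi i)=h(z)$.
\end{lemma}

\begin{proof}
On the line $\eta=0$ the claim follows from unitarity. Put
\[
D(z)=\tfrac12\Big(h(z+i\pi)+\overline{h(\bar z+i\pi)}\Big).
\]
This is an entire function of exponential type. For real $\xi$, the relation \eqref{sheets} with $m=1$ shows that
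\[
D(\xi)=\re h(\xi+i\pi)=\log|Z_1(e^\xi,2)|-\log|Z_2(e^\xi,2)| .
\]
If $|1+\alpha|=1$, then $|1+2\alpha|^2=1+2|\alpha|^2$. Therefore
\begin{equation}\label{Z2}
0\le\log|Z_j(\lambda,2)|\le\sigma_j(\lambda),\qquad\lambda>0 .
\end{equation}

If $d=2$ and the $j$-th condition is the Dirichlet one, let $r_j(\xi)$ be the fraction appearing in Lemma \ref{low}(2). In all other cases put $r_j=1$. In these other cases Lemma \ref{low}(1) gives $\sigma_j(\lambda)=O(\lambda^d)$ as $\lambda\to0$, because $2d-2\ge d$ always and $2d-4\ge d$ for $d\ge4$. The function $D_0=\log|r_1/r_2|$ is bounded on $\RR$. From Lemma \ref{low}, \eqref{Z2} and \eqref{avg} we obtain
\begin{equation}\label{ends}
\int_X^{X+1}|D-D_0|\,d\xi=\begin{cases}O\big(|X|e^{dX}\big),&X\to-\infty,\\ O\big(e^{(d-1)X}\big),&X\to+\infty.\end{cases}
\end{equation}

We have $D_0'=p/q$ with polynomials $p$ and $q$, and this fraction tends to zero at infinity. For $\phi\in C_c^\infty(\RR)$ define
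\[
\Phi(z)=e^{-(d-1/2)z}\int_\RR(qD'-p)(z-t)\,\phi(t)\,dt .
\]
This is an entire function of exponential type. On the real axis $qD'-p=q\,(D-D_0)'$. An integration by parts and \eqref{ends} show that $\Phi(\xi)$ decays exponentially as $\xi\to\pm\infty$, so its Fourier transform is real analytic. By the Paley--Wiener theorem this transform has compact support. Hence $\Phi=0$.

As $\phi$ is arbitrary, $D'=p/q$. Thus $D'$ is entire and tends to zero at infinity, so $D$ is constant. Letting $\xi\to-\infty$ gives $D=0$. The periodicity of $h$ follows by Schwarz reflection in the two lines.
\end{proof}

\begin{prop}\label{phases}
For every $\lambda>0$, the operators $A_1(\lambda)$ and $A_2(\lambda)$ have the same nonzero eigenvalues, with the same multiplicities.
\end{prop}

\begin{proof}
Fix $\lambda=e^\xi$. By Lemma \ref{period} there is $\vartheta\in(-\pi,\pi]$ with $e^{h(\xi)+h(\xi+i\pi)}=e^{i\vartheta}$. Multiply the identities \eqref{sheets} for $m=0,\dots,2k-1$, and use \eqref{h} and the periodicity of $h$. This gives
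\[
Z_1(\lambda,2k)=e^{ik\vartheta}Z_2(\lambda,2k),\qquad k=0,1,2,\dots
\]
By Lemma \ref{est}(1), the entire function
\[
w\mapsto e^{-i\vartheta w/2}Z_1(\lambda,2w)-e^{i\vartheta w/2}Z_2(\lambda,2w)
\]
has exponential type at most $\pi/2$. By Carlson's theorem \cite[Chapter 9]{Bo}, an entire function of exponential type less than $\pi$ which vanishes at all nonnegative integers is zero. Hence $Z_1(\lambda,\cdot)$ and $Z_2(\lambda,\cdot)$ have the same zeros with the same multiplicities. These zeros are the numbers $-1/\alpha_j(\lambda)$.
\end{proof}

\subsection{Inverse spectral data}\label{ssinv}

We integrate over the oriented lines $\ell=y+\RR\omega$ with the measure $dy\,d\omega$, and denote by $\kappa_{d-1}$ the volume of the unit ball in $\RR^{d-1}$. The following lemma is a form of the Cauchy--Crofton formula, and holds in every dimension.

\begin{lemma}\label{crofton}
For every obstacle,
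\[
\kappa_{d-1}|\partial\OO|-\Sh(\OO)=\int_{\ell\cap\OO\ne\emptyset}\big(k(\ell)-1\big)\,d\ell .
\]
This number is zero if and only if $\OO$ is convex.
\end{lemma}

\begin{proof}
By Sard's theorem almost every line is transversal to $\partial\OO$, and such a line meets $\partial\OO$ in $2k(\ell)$ points. The area formula gives
\[
\int2k(\ell)\,d\ell=\int_{\Sph}\Big(\int_{\partial\OO}|n\cdot\omega|\Big)d\omega=2\kappa_{d-1}|\partial\OO| .
\]
The lines meeting $\OO$ have measure $\Sh(\OO)$, and the identity follows.

If $\OO$ is convex, the integrand vanishes. If it is not, some segment with endpoints in $\OO$ meets the open set $\Omega$. Since $\OO$ is the closure of its interior, the endpoints can be taken in the interior. Then $k(\ell)\ge2$ on a nonempty open set of lines, and the integral is positive.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th-data} and \ref{th-main}]
By Proposition \ref{phases} the resonances determine the numbers $\alpha_j(\lambda)$ for all $\lambda>0$. These determine $\det S(\lambda)=\prod_j(1+\alpha_j(\lambda))$. The expansion \eqref{heat} then gives the volume, the area and, through the sign of its second term, the boundary condition.

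By \eqref{sigma} the same numbers determine $\sigma(\lambda)$, and Theorem \ref{th-high} gives $\Sh(\OO)$. The last item of Theorem \ref{th-data}, as well as Theorem \ref{th-main}, now follows from Lemma \ref{crofton}.
\end{proof}

\begin{cor}\label{cor}
Let $\OO_0$ be a convex obstacle in an even dimension $d$, and put
\[
r_-=\frac{|\OO_0|}{|\partial\OO_0|},\qquad r_+=\frac{d\,|\OO_0|}{\kappa_{d-1}r_-^{d-1}} .
\]
Every obstacle $\OO$ with the same resonances as $\OO_0$ is convex and, after a translation, satisfies $B_{r_-}\subset\OO\subset\overline{B_{r_+}}$. In particular, every sequence of such obstacles has a subsequence converging, modulo translations and in the Hausdorff metric, to a convex body with nonempty interior.
\end{cor}

\begin{proof}
The obstacle $\OO$ is convex and has the same volume and area as $\OO_0$. Its inner parallel bodies have area at most $|\partial\OO|$, so by the coarea formula its inradius is at least $r_-$. Place the center of an inscribed ball at the origin. For $x\in\OO\setminus\{0\}$, the cone with vertex $x$ and base $B_{r_-}\cap x^\perp$ lies in $\OO$. Comparing the volumes gives $|x|\le r_+$. The last claim follows from the Blaschke selection theorem.
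\end{proof}

\begin{remark}\label{rem-odd}
The parity of $d$ was used only to prove Proposition \ref{phases}. Thus, in every dimension $d\ge2$, the eigenvalues of $S(\lambda)$, $\lambda>0$, determine whether the obstacle is convex. For odd $d$ the resonances are given by the zeros of the single function $Z(\lambda,1)$, and our argument does not recover $\sigma(\lambda)$ from them. We leave the odd-dimensional version of Theorem \ref{th-main} open.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Be} J.~T. Beale, Purely imaginary scattering frequencies for exterior domains, Duke Math. J. 41 (1974).

\bibitem{Bo} R.~P. Boas, \emph{Entire functions}, Academic Press, 1954.

\bibitem{BG} T.~P. Branson, P.~B. Gilkey, The asymptotics of the Laplacian on a manifold with boundary, Comm. Partial Differential Equations 15 (1990).

\bibitem{C98} T.~J. Christiansen, Spectral asymptotics for compactly supported perturbations of the Laplacian on $\RR^n$, Comm. Partial Differential Equations 23 (1998).

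\bibitem{C08} T.~J. Christiansen, Resonances and balls in obstacle scattering with Neumann boundary conditions, arXiv:0801.0660.

\bibitem{C19} T.~J. Christiansen, Resonant rigidity for Schr\"odinger operators in even dimensions, arXiv:1712.07636.

\bibitem{CH} T.~J. Christiansen, P.~D. Hislop, Some remarks on resonances in even-dimensional Euclidean scattering, Trans. Amer. Math. Soc. 368 (2016), arXiv:1307.5822.

\bibitem{DH} K. Datchev, H. Hezari, Inverse problems in spectral geometry, arXiv:1108.5755.

\bibitem{ES} V. Enss, B. Simon, Finite total cross sections in nonrelativistic quantum mechanics, Comm. Math. Phys. 76 (1980).

\bibitem{F} G.~B. Folland, \emph{Introduction to partial differential equations}, 2nd ed., Princeton University Press, 1995.

\bibitem{GI} J. Gell-Redman, M. Ingremeau, Equidistribution of phase shifts in obstacle scattering, arXiv:1704.00966.

\bibitem{HZe} A. Hassell, S. Zelditch, Determinants of Laplacians in exterior domains, Internat. Math. Res. Notices (1999).

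\bibitem{HZw} A. Hassell, M. Zworski, Resonant rigidity of $S^2$, J. Funct. Anal. 169 (1999).

\bibitem{JK} A. Jensen, T. Kato, Asymptotic behavior of the scattering phase for exterior domains, Comm. Partial Differential Equations 3 (1978).

\bibitem{LSV} E. Lakshtanov, B.~D. Sleeman, B. Vainberg, High frequency scattering by a classically invisible body, arXiv:1008.3469.

\bibitem{LV} E. Lakshtanov, B. Vainberg, A priori estimates for high frequency scattering by obstacles of arbitrary shape, arXiv:1011.5261.

\bibitem{LP} P.~D. Lax, R.~S. Phillips, Decaying modes for the wave equation in the exterior of an obstacle, Comm. Pure Appl. Math. 22 (1969).

\bibitem{MT} A. Majda, M.~E. Taylor, The asymptotic behavior of the diffraction peak in classical scattering, Comm. Pure Appl. Math. 30 (1977).

\bibitem{McL} W. McLean, \emph{Strongly elliptic systems and boundary integral equations}, Cambridge University Press, 2000.

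\bibitem{Z} S. Zelditch, The inverse resonance problem for $\ZZ_2$-symmetric analytic obstacles in the plane, arXiv:math/0202075.

\end{thebibliography}

\end{document}
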